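# Weyl's law for the Fourier coefficients of cusp forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a semisimple group over a number field, noncompact at infinity. Let $U$ be any unipotent subgroup and $\psi$ an automorphic character of $U$. The $(\psi,U)$-Fourier coefficient vanishes on all cusp forms if it factors through a constant term. We prove that this is the only obstruction, and that in every other case the coefficients of cusp forms of fixed level and $K$-type obey a Weyl law. It follows that every split semisimple group has infinitely many globally generic cusp forms that are unramified at all places. We also obtain Zhou's conjectured orthogonality relation for Maass forms on $\mathrm{SL}_N(\mathbb Z)$ for all $N$, and the cuspidal Weyl law for all semisimple groups and $K$-types.

## 1. Introduction

### 1.1. Existence

Let $G$ be a connected semisimple group over a number field $k$, with centre $Z$, such that $G_\infty=G(k\otimes\mathbb R)$ is noncompact. Let $U$ be a unipotent $k$-subgroup and $\psi$ a unitary character of $U(k)\backslash U(\mathbb A)$, a space to which we give volume 1. Put
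$$\mathcal F\phi(g)=\int_{U(k)\backslash U(\mathbb A)}\phi(ug)\overline{\psi(u)}\,du .$$
A cuspidal representation is *$(\psi,U)$-generic* if $\mathcal F$ does not vanish on it.

Call $(U,\psi)$ **obstructed** if $U$ contains the unipotent radical $U_P$ of a proper $k$-parabolic subgroup and $\psi$ is trivial on $U_P(\mathbb A)$. In that case $\mathcal F$ kills every cusp form. The *Whittaker case* is the one where $U$ is the unipotent radical of a Borel $k$-subgroup and $\psi$ is nondegenerate. It is not obstructed.

**Theorem A.** *Suppose that $(U,\psi)$ is not obstructed.*

1. *Let $L\subset G(\mathbb A_f)$ be any compact open subgroup such that $\psi$ is trivial on $U(\mathbb A_f)\cap L$. Then infinitely many cuspidal representations contain an $L$-invariant form $\phi$ with $\mathcal F\phi|_{G_\infty}\ne0$.*
2. *Let $S$ be a finite set of finite places outside which $G$ and $\psi$ are unramified. Consider the $(\psi,U)$-generic cuspidal representations $\pi$ that are unramified at all finite places outside $S$. For any $(\psi_v,U(k_v))$-generic Bernstein classes $\mathfrak M_v$, $v\in S$, infinitely many of these $\pi$ have $\pi_v\in\mathfrak M_v$ for all $v\in S$. Moreover, the closure of the set of all their components $\pi_S$ contains the support of $L^2(U_S\backslash G_S,\psi_S)$.*
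3. *In the Whittaker case, if $Z(k)\subset L$, the forms in (1) can be taken spherical at infinity. In particular, every split $G$ has infinitely many globally generic cuspidal representations that are spherical at every place.*

Here a Bernstein class is generic if it contains a generic irreducible representation.

### 1.2. The main theorem

By restriction of scalars we take $k=\mathbb Q$. Fix a maximal compact subgroup $K\subset G_\infty$ and the Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$. Fix a maximal abelian subspace $\mathfrak a\subset\mathfrak p$ and an open Weyl chamber $\mathfrak a^+$. The Killing form identifies $\mathfrak g$ with its dual and gives a metric on $X=G_\infty/K$, whose base point is $o$. Put
$$d=\dim X,\qquad n=\dim U .$$
The imaginary part of the infinitesimal character of an irreducible representation $\pi$ defines a point $\lambda_\pi\in\overline{\mathfrak a^+}$; see (R1) below.

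For $x=go\in X$ write $K_x=gKg^{-1}$ and $\mathfrak p_x=\mathrm{Ad}(g)\mathfrak p\cong T_x^*X$. We use the following objects.

- $O_x=U_\infty x$ is a closed $n$-dimensional submanifold of $X$, and $\Delta_x$ is its stabilizer in $G(\mathbb Q)$.
- $Y_x$ is the preimage of $O_x$ in $G(\mathbb A)$. Its measure $dy$ comes from Riemannian measure on $O_x$, probability Haar measure on $K$, and Haar measure on $G(\mathbb A_f)$. Haar measure on $G(\mathbb A)$ is built in the same way from $X$.
- $\omega_x$ is the image of the measure $(2\pi)^{n-d}d\xi$ on the conormal space $\mathfrak p_x\cap\mathfrak u^\perp$ under the map sending $\xi$ to its conjugate in $\overline{\mathfrak a^+}$.

A *test function* is a smooth function $F$ on $Y_x$ such that $F(uy)=\psi(u)F(y)$ for $u\in U(\mathbb A)$. We require it to be compactly supported modulo $U(\mathbb A)$, right $K$-finite, and right invariant under some compact open $L\subset G(\mathbb A_f)$.

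Decompose $L^2_{\rm cusp}(G(\mathbb Q)\backslash G(\mathbb A))$ as an orthogonal sum of irreducible subspaces $\pi$. By admissibility there is a unique cusp form $F_\pi\in\pi$ such that
$$\langle\phi,F_\pi\rangle=\int_{U(\mathbb Q)\backslash Y_x}\mathcal F\phi(y)\overline{F(y)}\,dy$$
for all cusp forms $\phi\in\pi$. Thus $\|F_\pi\|^2$ is the sum of the squared absolute values of these Fourier coefficients over an orthonormal basis of $\pi$. Finally, put
$$Q(F)=\int_{\Delta_x\backslash Y_x}\Big|\sum_{\gamma\in U(\mathbb Q)\backslash\Delta_x}F(\gamma y)\Big|^2dy=\sum_{\gamma\in U(\mathbb Q)\backslash\Delta_x}\int_{U(\mathbb Q)\backslash Y_x}F(\gamma y)\overline{F(y)}\,dy .\tag{1.1}$$

**Theorem B.** *Suppose that $(U,\psi)$ is not obstructed. The following holds for almost every $x\in X$, and for every $x$ in the Whittaker case. For all test functions $F$ on $Y_x$ and all $h\in C_c(\overline{\mathfrak a^+})$,*
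$$\lim_{T\to\infty}T^{n-d}\sum_{\pi\ {\rm cuspidal}}h(\lambda_\pi/T)\,\|F_\pi\|^2=Q(F)\int h\,d\omega_x .$$

By approximation, $h$ may also be the indicator function of the unit ball.

### 1.3. Two further consequences

Let $\phi_j$ run over the Hecke–Maass cusp forms for $\mathrm{SL}_N(\mathbb Z)$. Let $A_j(\mathbf m)$, $\mathbf m\in\mathbb Z_{>0}^{N-1}$, be the Fourier coefficients of $\phi_j$, normalized by $A_j(1,\dots,1)=1$. Let $\lambda^{(j)}$ be the imaginary part of its Langlands parameter, in decreasing order.

**Theorem C.** *Let $N\ge2$ and $d=(N^2+N-2)/2$. There is a constant $c_N>0$ such that, for all $\mathbf m,\mathbf m'$ and every compactly supported Riemann integrable function $h$ on $\overline{\mathfrak a^+}$,*
$$\lim_{T\to\infty}T^{-d}\sum_jh(\lambda^{(j)}/T)\frac{A_j(\mathbf m)\overline{A_j(\mathbf m')}}{L(1,\phi_j,\mathrm{Ad})}=c_N\,\delta_{\mathbf m,\mathbf m'}\int_{\mathfrak a^+}h(\lambda)\prod_{a<b}(\lambda_a-\lambda_b)\,d\lambda .$$

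The Laplace eigenvalue of $\phi_j$ is $\frac12|\lambda^{(j)}|^2+O(1)$. So Theorem C proves Zhou's orthogonality conjecture [Zh, Conjecture 6.1] for both weights that he singles out: the sharp cutoff in the Laplace eigenvalue and, by partial summation, the Gaussian. His weighted vertical Sato–Tate law for these weights becomes unconditional for all $N$.

**Corollary D.** *Let $\Gamma=G(\mathbb Q)\cap L$ be a torsion-free congruence subgroup of the identity component of $G_\infty$, and let $\tau$ be an irreducible representation of $K$. The number of cuspidal Laplace eigenvalues at most $T^2$ on the associated vector bundle over $\Gamma\backslash X$ is asymptotic to*
$$\frac{\dim\tau\cdot\mathrm{vol}(\Gamma\backslash X)}{(4\pi)^{d/2}\,\Gamma(d/2+1)}\,T^d .$$

### 1.4. Previous results

*Existence.* The general constructions of generic cusp forms force cuspidality by a local condition. Henniart, Vignéras and Shahidi (see [Sh, Proposition 5.1]) and Prasad–Schulze-Pillot [PS] use a supercuspidal component. Khare–Larsen–Savin [KLS] use an integrable discrete series and allow auxiliary ramification. Sakellaridis–Venkatesh [SV, §16] globalize by weak containment, with an auxiliary place.

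Moy and Muić [MM], whose paper is our starting point, treat arbitrary $(U,\psi)$ and prescribed Bernstein classes. They assume that no proper $k$-parabolic subgroup has a Levi subgroup containing a conjugate of the Levi subgroup of $\mathfrak M_v$ for every $v\in S$. For isotropic $G$ this excludes full level and Iwahori level. Theorem A replaces their hypothesis by a necessary condition. Part (3) is known for $\mathrm{PGL}_N$, where all cusp forms are generic. For groups such as $F_4$ and $E_8$ we know of no earlier proof.

*Orthogonality.* The relation is due to Bruggeman [Br] for $N=2$, and to Blomer [Bl] and Goldfeld–Kontorovich [GK] for $N=3$. Goldfeld–Stade–Woodbury [GSW1] obtain it with a power saving for particular smooth weights. They assume temperedness at infinity, which they indicate can be avoided; see also [W] for $N=4$. For $N>5$ they also assume a conjectural lower bound for Rankin–Selberg $L$-functions and the Ishii–Stade conjecture. Jana [J] proves an orthogonality relation for all $N$, for a different family, ordered by analytic conductor and not restricted to spherical forms. Comtat [C] treats $\mathrm{GSp}_4$ in the level aspect.

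*Weyl's law.* The cuspidal Weyl law was conjectured by Sarnak. Müller [M1] proved it for $\mathrm{SL}_N$. Lindenstrauss–Venkatesh [LV] proved it for spherical forms on split adjoint groups, and Maiti [Ma] extended their work to all $K$-types. Finis–Lapid [FL] obtained a remainder term for Chevalley groups. Müller [M2] treats all $K$-types under a hypothesis on $L$-functions that is known for classical groups. Corollary D needs no such hypothesis.

Our results are unconditional, but they have no error terms.

### 1.5. Method

For the whole spectrum, Theorem B is a Kuznecov sum formula in the sense of Zelditch [Ze]. The difficulty is to discard the non-cuspidal spectrum, which carries all the mass when $(U,\psi)$ is obstructed.

We start from the observation of [LV] that the parameters of an Eisenstein series at $\infty$ and at a prime $p$ satisfy a relation. We show that, for the measure defined by Fourier coefficients, the two sides of this relation become independent. As in Duistermaat–Guillemin [DG], this reduces to showing that certain returning trajectories have measure zero (§4). The key step is a rigidity theorem (§5): if they have positive measure, then $(U,\psi)$ is obstructed. We never need to compute a Fourier coefficient of an Eisenstein series.

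## 2. Standard tools

Let $G_\infty=N_0AK$ be the Iwasawa decomposition and $M=Z_K(\mathfrak a)$. Let $\mathfrak t$ be a Cartan subalgebra of $\mathrm{Lie}\,M$, put $\mathfrak h=\mathfrak a\oplus i\mathfrak t$, and let $W$ be the Weyl group of $\mathfrak h_{\mathbb C}$. Choose positive roots so that $\mathfrak a^+$ consists of dominant vectors. The stabilizer in $W$ of any point of $\mathfrak a^+$ is the group $W_M$ fixing $\mathfrak a$ pointwise.

Fix a finite set $\tau$ of $K$-types, and let $\mathcal C$ be the Casimir operator. We consider only irreducible unitary representations containing a type in $\tau$.

**(R1) Parameters** [K]. Each such $\pi$ is a subquotient of some $\mathrm{Ind}_{MAN_0}^{G_\infty}(\sigma\otimes e^{\nu_0})$ with $\lambda_\pi:=\mathrm{Im}\,\nu_0\in\overline{\mathfrak a^+}$. Its infinitesimal character is $\nu_\pi=\nu_\sigma+\nu_0$, where $\nu_\sigma\in i\mathfrak t$. So $\lambda_\pi$ is the dominant element of $W\,\mathrm{Im}\,\nu_\pi$ and depends only on $\pi$.

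By the Langlands classification and the boundedness of matrix coefficients, $\mathrm{Re}\,\nu_\pi=O_\tau(1)$. Hence $\pi(\mathcal C)=-|\lambda_\pi|^2+O_\tau(1)$. If $\lambda_\pi\in\mathfrak a^+$, then $\mathrm{Re}\,\nu_0=0$. Indeed, unitarity gives $\nu_\sigma-\bar\nu_0=w\nu_\pi$ for some $w\in W$, and comparing imaginary parts shows that $w\in W_M$.

**(R2) Plancherel formula** [HC; K, Ch. XIII]. The part of $L^2(G_\infty)$ with $\lambda_\pi\in\mathfrak a^+$ consists of the principal series $\pi_{\sigma,\lambda}=\mathrm{Ind}(\sigma\otimes e^{i\lambda})$, with Plancherel measure $\beta_\sigma(\lambda)d\lambda$. The density is a product of rank-one factors, each a polynomial possibly multiplied by $\tanh$ or $\coth$. Its total degree is $d-r$, where $r=\dim\mathfrak a$. So $T^{r-d}\beta_\sigma(T\lambda)$ and its derivatives are bounded on compact subsets of $\mathfrak a^+$, uniformly for $T\ge1$.

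**(R3) Multipliers** [A, Theorem III.4.2]. Let $m(\nu)=\int_{\mathfrak h}\alpha(v)e^{\langle\nu,v\rangle}dv$, where $\alpha$ is smooth, $W$-invariant and supported in the ball of radius $R$. There is a function in $C_c^\infty(G_\infty)$ that acts in each $\pi$ as $m(\nu_\pi)$ times the projection to the types in $\tau$. Its support lies in a compact set depending only on $R$. (Apply Arthur's theorem to an approximate identity and pass to the limit by the Plancherel formula.)

**(R4) Heat kernel** [BGV, Ch. 2; M1]. Functions on $G_\infty$ with right $K$-types in $\tau$ are the sections of a homogeneous vector bundle on $X$, on which $-\mathcal C$ is of Laplace type. Let $P$ be a homogeneous $W$-invariant polynomial, extended to an invariant polynomial on $\mathfrak g_{\mathbb C}$. Then $P(\nu_\pi)$ is the eigenvalue of a central differential operator with scalar leading symbol $P(i\xi)$. For $T\ge1$ the kernel $k_T$ of $P(\nu/T)e^{\mathcal C/T^2}$ satisfies
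$$|k_T(x,x')|\ll T^de^{-cT^2\mathrm{dist}(x,x')^2},$$
$$T^{-d}k_T(x,\exp_x(v/T))\longrightarrow(2\pi)^{-d}\int_{\mathfrak p_x}P(i\xi)e^{-|\xi|^2-i\langle\xi,v\rangle}d\xi\cdot\mathrm{Id}.$$

**(R5) Spectral decomposition** (Langlands; see [MW]). The orthogonal complement of $L^2_{\rm cusp}$ is a direct integral of subquotients of representations $\mathrm{Ind}_{P(\mathbb A)}^{G(\mathbb A)}\varrho$. Here $P\neq G$ is a standard $\mathbb Q$-parabolic subgroup, and $\varrho$ is a cuspidal representation of its Levi subgroup, not necessarily unitary.

**Pairings.** Let $\mu_1,\mu_2$ be compactly supported measures on $G_\infty$ with right $K$-types in $\tau$. By (R4), $e^{t\mathcal C}\mu_i$ is square-integrable for $t>0$. Multiply the spectral measure of this pair of vectors by $e^{-2t\pi(\mathcal C)}$. The resulting measure $E_{\mu_1,\mu_2}$ on the unitary dual is independent of $t$. We write
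$$\langle m\mu_1,\mu_2\rangle=\int m\,dE_{\mu_1,\mu_2}.$$
If $m$ is given by a kernel as in (R3) or (R4), this is the integral of that kernel against $\mu_1\otimes\bar\mu_2$. The same definitions apply to right $L$-invariant measures on $G(\mathbb A)$ and on $G(\mathbb Q)\backslash G(\mathbb A)$.

An *orbit* will mean an orbit in $X$ of a conjugate of $U_\infty$. A *density on an orbit* is a measure $f\,dy$ on its preimage in $G_\infty$, where $f$ is smooth and compactly supported, with right $K$-types in $\tau$.

## 3. The whole spectrum

**Lemma 3.1.** *Let $\mu_i=f_i\,dy$ be densities on orbits $O_1,O_2$, and put $m=P(\nu/T)e^{\mathcal C/T^2}$. Then $T^{n-d}\langle m\mu_1,\mu_2\rangle$ is bounded. It tends to $0$ if $O_1\ne O_2$. If $O_1=O_2=O_x$, it tends to*
$$\int f_1\bar f_2\,dy\cdot\int P(i\lambda)e^{-|\lambda|^2}d\omega_x(\lambda).$$

*Proof.* Fix $x_2\in O_2$ and integrate $T^{n-d}k_T(x_2,\cdot)f_1$ over $O_1$. By (R4) the result is uniformly bounded, and it tends to $0$ if $x_2\notin O_1$. Distinct orbits are closed connected analytic submanifolds of the same dimension, so they meet in a null subset of each.

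If $O_1=O_2$, rescale $O_1$ by $T$ around $x_2$. Integrating the limit in (R4) over the tangent space gives, by Fourier inversion, $(2\pi)^{n-d}\int P(i\xi)e^{-|\xi|^2}d\xi$ over the conormal space. By homogeneity this does not depend on $x_2$. Now apply dominated convergence. ∎

Taking $P=1$ gives, for every density $\mu$ and all $T\ge1$,
$$E_{\mu,\mu}\{|\lambda|\le T\}\ll T^{d-n},\qquad\text{hence}\qquad\int(1+|\lambda|/T)^{-d-1}dE_{\mu,\mu}\ll T^{d-n}.\tag{3.1}$$

Let $F$ be a test function on $Y_x$, of level $L$ and with types in $\tau$. Using a right $KL$-invariant partition of unity, write $F(y)=\sum_{\delta\in U(\mathbb Q)}F_0(\delta y)$ with $F_0$ compactly supported. Put
$$\mu_0=F_0\,dy,\qquad\mu=\sum_{\gamma\in G(\mathbb Q)}\gamma\mu_0 .$$
Then $\mu$ is a compactly supported measure on $G(\mathbb Q)\backslash G(\mathbb A)$. Its spectral measure $E=E_{\mu,\mu}$ is a sum $E^{\rm cusp}+E^{\rm nc}$ of positive measures, and $E^{\rm cusp}=\sum_\pi\|F_\pi\|^2\delta_{\pi_\infty}$.

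**Proposition 3.2.** *For every $x$, the measure $E$ satisfies (3.1), and*
$$T^{n-d}\int h(\lambda/T)\,dE\longrightarrow Q(F)\int h\,d\omega_x\qquad\big(h\in C_c(\overline{\mathfrak a^+})\big).$$
*The walls of $\overline{\mathfrak a^+}$ have $\omega_x$-measure zero.*

*Proof.* For $m$ as in Lemma 3.1, unfolding gives
$$\langle m\mu,\mu\rangle=\sum_{\gamma\in G(\mathbb Q)}\langle m\,\gamma\mu_0,\mu_0\rangle .\tag{3.2}$$
Each term is a finite sum of pairings between densities on $\gamma O_x$ and $O_x$. It vanishes unless $\gamma$ lies in a fixed compact subset of $G(\mathbb A_f)$. The number of such $\gamma$ with $\mathrm{dist}(o,\gamma o)\le R$ grows at most exponentially in $R$. So the Gaussian bound allows us to take limits term by term, and only $\gamma\in\Delta_x$ survive:
$$T^{n-d}\int P(\nu/T)e^{\pi(\mathcal C)/T^2}dE\longrightarrow Q(F)\int P(i\lambda)e^{-|\lambda|^2}d\omega_x .$$

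The case $P=1$ proves (3.1) for $E$. Hence the images of $T^{n-d}E$ under $\lambda/T$ have uniformly polynomial growth. By (R1), any vague limit of them has the same integrals against the functions $P(\lambda)e^{-|\lambda|^2}$ as $Q(F)\omega_x$. Multiply both measures by $e^{-|\lambda|^2}$ and average over $W$. We obtain two measures on $\mathfrak h$ with Gaussian decay and the same moments, so they are equal. Since $\overline{\mathfrak a^+}$ injects into $\mathfrak h/W$, the limit is $Q(F)\omega_x$.

Finally, $\mathfrak u$ lies in the nilpotent part of an Iwasawa decomposition with compact part $K_x$. So $\mathfrak p_x\cap\mathfrak u^\perp$ contains a maximal abelian subspace of $\mathfrak p_x$. Its singular elements therefore form a proper algebraic subset. ∎

## 4. An oscillatory estimate

Identify the regular covectors of $X$ with $G_\infty/M\times\mathfrak a^+$, by sending $(gM,\lambda)$ to the covector $\mathrm{Ad}(g)\lambda$ at $go$. For an orbit $O$ of a conjugate $U'$ of $U_\infty$, the regular part of the conormal bundle is the $d$-dimensional analytic manifold
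$$\Lambda(O)=\{(gM,\lambda):go\in O,\ \mathrm{Ad}(g)\lambda\perp\mathfrak u'\}.$$
Let $H\in\mathfrak a$. We say that $O_1$ is **$H$-parallel** to $O_2$ if the map $(gM,\lambda)\mapsto(ge^HM,\lambda)$ sends a nonempty open subset of $\Lambda(O_2)$ into $\Lambda(O_1)$.

**Proposition 4.1.** *Let $\mu_i$ be densities on $O_i$, and let $h\in C_c^\infty(\mathfrak a^+)$. If $O_1$ is not $H$-parallel to $O_2$, then*
$$\big\langle h(\lambda/T)e^{i\langle\lambda,H\rangle}\mu_1,\mu_2\big\rangle=o(T^{d-n}).$$

*Proof.* By (R2) the pairing equals
$$\sum_{\sigma,e}\int_{\mathfrak a^+}h(\lambda/T)e^{i\langle\lambda,H\rangle}\iint\langle\pi_{\sigma,\lambda}(g_2)e,\pi_{\sigma,\lambda}(g_1)e\rangle\,d\mu_1(g_1)\,d\bar\mu_2(g_2)\,\beta_\sigma(\lambda)\,d\lambda .$$
The sum is finite: $e$ runs over an orthonormal basis of the $\tau$-isotypic part in the compact picture.

For $x=go$ and $b=kM\in K/M$, define $\mathsf a(x,b)\in\mathfrak a$ by $k^{-1}g\in N_0e^{\mathsf a(x,b)}K$. The inner product above is the integral over $K/M$ of $e^{i\langle\lambda,\mathsf a(g_2o,b)-\mathsf a(g_1o,b)\rangle}$ times a smooth function independent of $\lambda$. After replacing $\lambda$ by $T\lambda$, the pairing becomes
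$$T^d\int_{O_1\times O_2\times\mathfrak a^+\times K/M}e^{iT\Phi}a_T,\qquad\Phi=\langle\lambda,\,H+\mathsf a(x_2,b)-\mathsf a(x_1,b)\rangle .$$
The amplitudes $a_T$ have a common compact support, and each of their derivatives is bounded uniformly in $T$. The domain has dimension $2n+d$. We must show that the integral is $o(T^{-n})$.

*The critical set.* Put $\theta=(\lambda,b)$, and let $b_0$ be the base point of $K/M$. The map $gM\mapsto(go,gb_0)$ identifies $G_\infty/M$ with $X\times K/M$. Under it,
$$d_x\langle\lambda,\mathsf a(x,b)\rangle=\mathrm{Ad}(g)\lambda .\tag{4.1}$$
Let $g_iM$ correspond to $(x_i,b)$. Stationarity in $x_i$ says that $(g_iM,\lambda)\in\Lambda(O_i)$.

The function $\Phi$ on $X\times X\times\mathfrak a^+\times K/M$ is $G_\infty$-invariant. To study stationarity in $\theta$ we may therefore assume $g_2=1$ and $g_1=n_0a\in N_0A$. Stationarity in $\lambda$ gives $a=e^H$. By (4.1), stationarity in $b$ gives $\mathrm{Ad}(n_0)\lambda\perp\mathfrak k$. Then $\mathrm{Ad}(n_0)\lambda-\lambda\in\mathfrak n_0\cap\mathfrak p=0$, and so $n_0=1$ because $\lambda$ is regular. Thus $g_1M=g_2e^HM$.

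The critical set is therefore a smooth image of the set of points of $\Lambda(O_2)$ that are sent into $\Lambda(O_1)$. That set is analytic, and by hypothesis it has empty interior. So the critical set has $d$-dimensional Hausdorff measure zero.

*The Hessian.* For fixed $x$, (4.1) maps $\theta$ diffeomorphically onto the regular elements of $\mathfrak p_x$. Hence each block $\Phi_{x_i\theta}$ has rank $n$. Also $\Phi_{x_1x_2}=0$. Let $(\dot x_1,\dot x_2,\dot\theta)$ be in the kernel of the Hessian at a critical point. The $x_2$-rows confine $(\dot x_2,\dot\theta)$ to a space of dimension $d$, and the $\theta$-rows then determine $\dot x_1$. So the Hessian has rank at least $2n$.

*Conclusion.* Away from the critical set, integration by parts gives rapid decay. Near a critical point, choose coordinates $(y,z)\in\mathbb R^{2n}\times\mathbb R^d$ with $\Phi_{yy}$ invertible. Stationary phase in $y$ turns the localized integral into
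$$T^{-n}\int e^{iT\Psi(z)}c_T(z)\,dz+O(T^{-n-1}),$$
where $\Psi(z)=\Phi(y(z),z)$ and $c_T$ is bounded in $C_c^\infty$. The critical points of $\Psi$ are projections of critical points of $\Phi$, so they form a null set. Remove a neighbourhood of this set of small measure and integrate by parts on the rest. This shows that the last integral tends to $0$. ∎

## 5. Rigidity

Fix a nontrivial character $\psi_0$ of $\mathbb Q\backslash\mathbb A$. Then $\psi(\exp Y)=\psi_0(\ell(Y))$ for a rational linear form $\ell$ on $\mathfrak u$ that vanishes on $[\mathfrak u,\mathfrak u]$. Let $J\subset G$ be the algebraic group of elements that normalize $U$ and fix $\ell$.

**Lemma 5.1.** *Let $\gamma\in G(\mathbb Q)$. If $\gamma O_x$ is $H$-parallel to $O_x$ for some $H\in\mathfrak a$, then $\gamma$ normalizes $U$. In particular $\Delta_x$ normalizes $U$.*

*Proof.* Put $U'=\gamma U_\infty\gamma^{-1}$. Replacing $g$ by $ge^H$ does not change $\mathrm{Ad}(g)\lambda$. So a nonempty open set of conormal covectors of $O_x$ annihilates the vector fields coming from $\mathfrak u'$. By analyticity all conormal covectors do. These fields are therefore tangent to $O_x$, so $U'$ preserves $O_x$ and $U'\subset K_xU_\infty$.

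Since $U$ has no algebraic characters, Chevalley's theorem gives a vector $v$ in a representation of $G$ whose stabilizer is exactly $U$. The set $U'v\subset K_xv$ is bounded. The map $Y\mapsto\exp(Y)v$ on $\mathfrak u'$ is polynomial, hence constant. So $U'\subset U_\infty$, and equality follows by dimension. ∎

**Theorem 5.2.** *Suppose that $(U,\psi)$ is not obstructed. Let $\gamma\in J(\mathbb Q)$ and $0\neq H\in\mathfrak a$. For almost every $x$, the orbit $\gamma O_x$ is not $H$-parallel to $O_x$. In the Whittaker case this holds for every $x$.*

*Proof.* Put
$$\Sigma=\{(g,\lambda)\in G_\infty\times\mathfrak a^+:\mathrm{Ad}(g)\lambda\perp\mathfrak u\}.$$
Since $U_\infty\cap K_x=1$, the restriction map $\mathfrak p_x\to\mathfrak u^*$ is onto for every $x$. So the equations defining $\Sigma$ are independent, even on each fibre over $X$. Thus $\Sigma$ is an analytic manifold and $\Sigma\to X$ is a submersion. The fibres of the submersion $\Sigma/M\to U_\infty\backslash X$ are the manifolds $\Lambda(O_x)$.

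The condition $ge^Ho\in\gamma U_\infty go$ defines an analytic subset of $\Sigma$. If this subset is null, Fubini's theorem gives the first assertion. Otherwise it contains a nonempty open set $V$, on which we can write
$$g':=\gamma^{-1}ge^H=ugk$$
with $u\in U_\infty$ and $k\in K$ depending smoothly on $(g,\lambda)$. We show that $(U,\psi)$ is then obstructed.

*Step 1: $k\in M$.* Compute the one-form $\langle\lambda,g'^{-1}dg'\rangle$ on $V$ in two ways. The first expression for $g'$ gives $\langle\lambda,g^{-1}dg\rangle$. The second gives
$$\langle\mathrm{Ad}(g')\lambda,\,du\,u^{-1}\rangle+\langle\mathrm{Ad}(k)\lambda,\,g^{-1}dg\rangle+\langle\lambda,\,k^{-1}dk\rangle .$$
The first term vanishes because $\mathrm{Ad}(g')\lambda=\mathrm{Ad}(\gamma^{-1}g)\lambda\perp\mathfrak u$. The third vanishes because $\lambda\perp\mathfrak k$. Hence $\langle\mathrm{Ad}(k)\lambda-\lambda,\,g^{-1}dg\rangle=0$ on $V$. As $V\to X$ is a submersion, we get $\mathrm{Ad}(k)\lambda=\lambda$. So $k\in M$.

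*Step 2: $\mathrm{Ad}(g)H$ is constant modulo $\mathfrak u$.* We have $\gamma u=ge^Hk^{-1}g^{-1}$. By Step 1, the hyperbolic part of this element in the real Jordan decomposition is $\exp\mathrm{Ad}(g)H$. Since $\gamma u\in J(\mathbb R)$, it follows that $\mathrm{Ad}(g)H\in\mathrm{Lie}\,J$. Its image in $\mathrm{Lie}(J/U)$ is the logarithm of the hyperbolic part of the image of $\gamma$. This does not depend on $(g,\lambda)\in V$.

*Step 3: a dimension bound.* Fix $(g,\lambda)\in V$, and put $\xi=\mathrm{Ad}(g)\lambda$ and $H_0=\mathrm{Ad}(g)H$. If $Y\in\mathfrak g$ and $[Y,\xi]\in\mathfrak u^\perp$, then the curve $(e^{tY}g,\lambda)$ is tangent to $\Sigma$ at $t=0$. Differentiating Step 2 gives
$$[Y,\xi]\in\mathfrak u^\perp\ \Longrightarrow\ [Y,H_0]\in\mathfrak u .\tag{5.1}$$

The operator $\mathrm{ad}\,H_0$ is semisimple and preserves $\mathfrak u$. Put $\mathfrak g_1=[H_0,\mathfrak g]$ and $\mathfrak u_1=[H_0,\mathfrak u]=\mathfrak u\cap\mathfrak g_1$. The space $\mathfrak g_1$ is the orthogonal complement of $\ker\mathrm{ad}\,H_0$, so
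$$\dim(\mathfrak u^\perp\cap\mathfrak g_1)=\dim\mathfrak g_1-\dim\mathfrak u_1 .$$
Since $\lambda$ is regular, $\ker\mathrm{ad}\,\xi\subset\ker\mathrm{ad}\,H_0$, and $\mathrm{ad}\,\xi$ is invertible on $\mathfrak g_1$. By (5.1), the operator $(\mathrm{ad}\,H_0)(\mathrm{ad}\,\xi)^{-1}$ injects $\mathfrak u^\perp\cap\mathfrak g_1$ into $\mathfrak u_1$. Therefore
$$\dim\mathfrak u_1\ge\tfrac12\dim\mathfrak g_1 .\tag{5.2}$$

*Step 4: the parabolic subgroup.* Complexify. The solvable algebra $\mathbb CH_0+\mathfrak u$ lies in a Borel subalgebra $\mathfrak b=\mathfrak c\oplus\mathfrak n$. Here $\mathfrak u\subset\mathfrak n$, and we may choose the Cartan subalgebra $\mathfrak c$ to contain $H_0$. The space $[H_0,\mathfrak n]$ contains $\mathfrak u_1$ and has dimension $\frac12\dim\mathfrak g_1$. By (5.2) it equals $\mathfrak u_1$.

Let $\mathfrak v$ be the subalgebra generated by $\mathfrak u_1$. It is normalized by $\mathfrak u_1$ and by the centralizer of $H_0$ in $\mathfrak n$, so it is an ideal of $\mathfrak n$. Since $H_0\neq0$, it contains a simple root space $\mathfrak g_\alpha$. The simple root spaces generate $\mathfrak n$, so $\mathfrak v$ contains every positive root space whose root involves $\alpha$. That is, $\mathfrak v$ contains the nilradical $\mathfrak q^\perp$ of a proper parabolic subalgebra $\mathfrak q$.

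Since $H_0\in\mathrm{Lie}\,J$, the form $\ell$ vanishes on $\mathfrak u_1$, and hence on $\mathfrak v$. Thus the rational subspace $\mathfrak u_0=\ker\ell\subset\mathfrak u$ satisfies
$$\mathfrak b\subset\mathfrak u_0^\perp\subset\mathfrak q .$$
The subalgebra generated by $\mathfrak u_0^\perp$ is therefore a proper parabolic subalgebra defined over $\mathbb Q$. Its nilradical is its orthogonal complement, which lies in $\mathfrak u_0$. So $(U,\psi)$ is obstructed, a contradiction.

*The Whittaker case.* Here $J=ZU$, so $\gamma O_x=O_x$. At any $x'\in O_x$, the conormal space is the abelian part $\mathfrak a'$ of an Iwasawa decomposition $G_\infty=U_\infty e^{\mathfrak a'}K_{x'}$. If $(gM,\lambda)\in\Lambda(O_x)$ and $go=x'$, then regularity of $\lambda$ gives $0\ne\mathrm{Ad}(g)H\in\mathfrak a'$. Hence $ge^Ho\notin O_x$. ∎

## 6. Proof of Theorem B

Let $\mathcal H\subset\mathfrak a\setminus\{0\}$ be the countable set of vectors $(\log p)\beta$. Here $p$ is a prime, and $\beta$ is a nontrivial cocharacter of the maximal $\mathbb R$-split torus with Lie algebra $\mathfrak a$. By Theorem 5.2, we may assume that no $\gamma O_x$ with $\gamma\in J(\mathbb Q)$ is $H$-parallel to $O_x$ for any $H\in\mathcal H$.

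Fix $F$, and let $\mu_0,\mu,E$ be as in §3. Choose a prime $p$ at which $G$ is split and $L$ contains a hyperspecial subgroup $G(\mathbb Z_p)$. Let $\Omega$ be the compact space of unitary Satake parameters at $p$. The spherical Hecke algebra commutes with $G_\infty$. So $E$ and $E^{\rm nc}$ refine to measures in the pair $(\pi_\infty,s)$, $s\in\Omega$.

The next lemma is a form of the observation of Lindenstrauss and Venkatesh.

**Lemma 6.1.** *There are a finite set $\mathcal H_0\subset\mathcal H$ and a closed set $\mathcal Z\subset S^1\times\Omega$, with finite fibres over $\Omega$, such that $E^{\rm nc}$ is carried by*
$$\bigcup_{H\in\mathcal H_0}\{(\pi_\infty,s):(e^{i\langle\lambda_\pi,H\rangle},s)\in\mathcal Z\}.$$

*Proof.* For each proper standard $\mathbb Q$-parabolic subgroup $P$, fix a nontrivial rational cocharacter $\beta_P$ of the centre of its Levi subgroup. Let $\pi$ be a subquotient of $\mathrm{Ind}_P^G\varrho$ as in (R5), with $\pi^L\ne0$. Composing the central character of $\varrho$ with $\beta_P$ gives a Hecke character $\chi$ of $\mathbb Q$.

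The set $P(\mathbb A_f)\backslash G(\mathbb A_f)/L$ is finite, and a nonzero $L$-fixed vector of the induced representation is nonzero at one of a fixed set of representatives. So $\chi$ is trivial on an open subgroup of $\widehat{\mathbb Z}^\times$ that is independent of $\varrho$. After replacing $\beta_P$ by a fixed multiple, we always have $\chi=|\cdot|^z$ for some $z\in\mathbb C$.

At infinity, embed $\varrho_\infty$ in a minimal principal series and induce in stages. This gives $\mathrm{Im}\,z=\langle\lambda_\pi,\beta\rangle$ for one of the finitely many $G_\infty$-conjugates $\beta\in\mathfrak a$ of $\beta_P$.

At $p$, view $s$ as a Weyl orbit of unramified characters $\chi_s$ of a fixed split maximal torus. The representations $\pi_p$ and $\varrho_p$ have the same cuspidal support. So $\chi_s(\beta'(p))=p^{-z}$ for some cocharacter $\beta'$ of this torus conjugate to $\beta_P$. Hence
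$$e^{i\langle\lambda_\pi,(\log p)\beta\rangle}=|\chi_s(\beta'(p))|\,/\,\chi_s(\beta'(p)).$$
Let $\mathcal H_0$ consist of the vectors $(\log p)\beta$. Let the fibre of $\mathcal Z$ over $s$ consist of the values of the right side, as $P$ and $\beta'$ range over their finitely many possibilities. ∎

**Lemma 6.2.** *Let $H\in\mathcal H$ and $h\in C_c^\infty(\mathfrak a^+)$. Let $f$ be a spherical Hecke function at $p$, with Satake transform $\hat f$. Then*
$$\int h(\lambda/T)e^{i\langle\lambda,H\rangle}\hat f(s)\,dE=o(T^{d-n}).$$

*Proof.* We first approximate $m_T^0=h(\lambda/T)e^{i\langle\lambda,H\rangle}$ by a multiplier whose kernel has bounded support.

Let $\mathfrak h^+\subset\mathfrak h$ be the open set on which every positive root not vanishing on $\mathfrak a$ is positive. It is $W_M$-stable. Suppose $\lambda\in\overline{\mathfrak a^+}$ and $w\lambda\in\mathfrak h^+$. Then some $W_M$-conjugate of $w\lambda$ is dominant, and so equals $\lambda$. Hence $\lambda\in\mathfrak a^+$ and $w\in W_M$. Extend $h$ to $\tilde h\in C_c^\infty(\mathfrak h^+)$. By the last assertion of (R1),
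$$m_T^0(\pi)=|W_M|^{-1}\sum_{w\in W}\tilde h(w\lambda_\pi/T)\,e^{\langle w\nu_\pi,H\rangle}.$$

Let $\varepsilon>0$. Since $C_c^\infty(\mathfrak h)$ is dense in the Schwartz space, there is a Laplace transform $q$ of a function in $C_c^\infty(\mathfrak h)$ with $|q(iv)-\tilde h(v)|\le\varepsilon(1+|v|)^{-d-1}$ on $\mathfrak h$. Put
$$m_T(\nu)=|W_M|^{-1}\sum_{w\in W}q(w\nu/T)\,e^{\langle w\nu,H\rangle}.$$
As $\mathrm{Re}\,\nu_\pi$ is bounded, for $T$ large in terms of $\varepsilon$ we have
$$|m_T(\nu_\pi)-m_T^0(\pi)|\ll\varepsilon(1+|\lambda_\pi|/T)^{-d-1},\tag{6.1}$$
with an implied constant independent of $\varepsilon$. For large $T$, (R3) applies to $m_T$ with $R=|H|+1$.

Write $R(f)$ for right convolution by $f$. Unfolding as in (3.2) gives
$$\int m_T\hat f\,dE=\sum_{\gamma\in G(\mathbb Q)}\langle m_TR(f)\gamma\mu_0,\mu_0\rangle .$$
Only a finite set of $\gamma$ contributes, and this set is independent of $T$ and $\varepsilon$.

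Suppose that $\gamma$ normalizes $U$ but $\gamma\notin J(\mathbb Q)$. The terms in the coset $\gamma U(\mathbb Q)$ add up to $\int_{U(\mathbb Q)\backslash Y_x}\varphi\bar F\,dy$, where $\varphi=m_TR(f)\gamma(F\,dy)$. This smooth function satisfies $\varphi(ug)=\psi(\gamma^{-1}u\gamma)\varphi(g)$. So the integral is zero, by orthogonality of characters of $U(\mathbb Q)\backslash U(\mathbb A)$. Discard all such cosets.

Every remaining $\gamma$ either does not normalize $U$ or lies in $J(\mathbb Q)$. By Lemma 5.1 and the choice of $x$, the orbit $\gamma O_x$ is not $H$-parallel to $O_x$. In these finitely many terms, and on the left side, replace $m_T$ by $m^0_T$. By (6.1), (3.1) and the Cauchy–Schwarz inequality, the total error is $O(\varepsilon T^{d-n})$. Each term on the right is now $o(T^{d-n})$ by Proposition 4.1. Let $\varepsilon\to0$. ∎

We can now finish the proof. Fix $H\in\mathcal H_0$ and $0\le h\in C_c^\infty(\mathfrak a^+)$. Let $\vartheta_T$ be the image of $T^{n-d}h(\lambda/T)E$ under the map
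$$(\pi_\infty,s)\mapsto(e^{i\langle\lambda_\pi,H\rangle},s)\in S^1\times\Omega .$$
These measures have bounded mass. Let $\vartheta$ be any weak limit point. Applying Lemma 6.2 to $jH$ gives $\int z^j\hat f(s)\,d\vartheta=0$ for all integers $j\neq0$. The functions $\hat f$ are dense in $C(\Omega)$ by the Stone–Weierstrass theorem. So $\vartheta$ is the product of Haar measure on $S^1$ and a measure on $\Omega$.

Since $\mathcal Z$ has finite fibres, $\vartheta(\mathcal Z)=0$. Since $\mathcal Z$ is closed, $\vartheta_T(\mathcal Z)\to0$. Summing over $\mathcal H_0$ and using Lemma 6.1, we obtain
$$\int h(\lambda/T)\,dE^{\rm nc}=o(T^{d-n}).$$
By Proposition 3.2, a thin neighbourhood of the walls in a bounded region carries arbitrarily little of the rescaled measure $E\ge E^{\rm nc}$ in the limit. So the last estimate holds for all $h\in C_c(\overline{\mathfrak a^+})$. Subtracting it from Proposition 3.2 proves Theorem B. ∎

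## 7. Proofs of Theorem A and Corollary D

Fix $x=go$ for which Theorem B holds. Let $\mathcal V$ be the compact induction of $\psi$ from $U(\mathbb A_f)$ to $G(\mathbb A_f)$, with its $L^2$-norm. For a $K$-finite function $f$ on $K$ and $v\in\mathcal V$, define a test function by
$$(f\otimes v)(ugk,g_f)=\psi_\infty(u)f(k)v(g_f).$$
The next lemma uses the support-shrinking device of [MM].

**Lemma 7.1.** *On any finite-dimensional subspace of $\mathcal V$, the Hermitian form $v\mapsto Q(f\otimes v)$ can be made arbitrarily close to $\|v\|^2$ by a suitable choice of $f$.*

*Proof.* Only finitely many cosets contribute to (1.1), and they lie in a set independent of $f$. By Lemma 5.1, each $\gamma\in\Delta_x$ acts on $U_\infty\backslash U_\infty gK\cong K$. It has no fixed point unless $\gamma\in U(\mathbb Q)$. So for a continuous $f\ne0$ of small enough support, only the trivial coset contributes. After scaling $f$, we have $Q(f\otimes v)=\|v\|^2$. Now approximate $f$ uniformly by $K$-finite functions. ∎

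*Proof of Theorem A.* Given $v\neq0$, choose $f$ with $Q(f\otimes v)>0$. By Theorem B, $(f\otimes v)_\pi\neq0$ for representations $\pi$ with $|\lambda_\pi|$ arbitrarily large. These $\pi$ are $(\psi,U)$-generic, and the map $v\mapsto(f\otimes v)_\pi$ is $G(\mathbb A_f)$-equivariant.

(1) Take $v$ supported on $U(\mathbb A_f)L$, with $v(ul)=\psi(u)$. Then $\phi=(f\otimes v)_\pi$ has the required properties.

(2) If an irreducible member of $\mathfrak M_v$ is generic, its contragredient is a quotient of $\text{c-Ind}\,\bar\psi_v$. Complex conjugation carries the contragredient class to $\mathfrak M_v$. So the $\mathfrak M_v$-component of $\text{c-Ind}\,\psi_v$ is nonzero. Take a pure tensor in $\mathcal V$ whose factors at $S$ lie in these components and whose other factors are the unramified vectors. Equivariance gives the first assertion.

For the second, let $v\in\mathcal V$ be unramified outside $S$, with arbitrary $S$-factor, and let $C\subset G_S$ be compact. Apply Lemma 7.1 to the span of $v$ and its translates by $C$, and polarize Theorem B. This shows that $\langle R(g_S)v,v\rangle$ is a uniform limit on $C$ of finite sums of diagonal matrix coefficients of the representations $\pi_S$ in question. So $L^2(U_S\backslash G_S,\psi_S)$ is weakly contained in their direct sum, as claimed.

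(3) In (1.1), only $\gamma\in J(\mathbb Q)=Z(\mathbb Q)U(\mathbb Q)$ contribute, by orthogonality of characters. Take $v$ as in (1) and $f=1$. Then $F=1\otimes v$ is $Z(\mathbb Q)$-invariant, so $Q(F)>0$. For split $G$, take for $L$ a conjugate of the standard maximal compact subgroup by a torus element, chosen so that $\psi$ is trivial on $U(\mathbb A_f)\cap L$. ∎

*Proof of Corollary D.* Take $U=1$ and $\mathrm{vol}(L)=1$. Let $F=f\otimes1_L$, where $f$ runs over an orthonormal basis of the $\tau$-isotypic part of $L^2(K)$. Since $\Gamma\cap K_x=1$, we have $Q(F)=1$. Summing Theorem B over $f$ gives, for almost every $g\in G_\infty$,
$$T^{-d}\sum_\phi\int_K|\phi(gk)|^2dk\longrightarrow\frac{(\dim\tau)^2}{(4\pi)^{d/2}\,\Gamma(d/2+1)} .$$
Here $\phi$ runs over an orthonormal basis of the part of $L^2_{\rm cusp}(\Gamma\backslash G_\infty)$ of type $\tau$ with $|\lambda|\le T$. The dimension of that space is $\dim\tau$ times the corresponding number of eigensections. Integrate over $\Gamma\backslash X$. Fatou's lemma and (R1) give the asserted lower bound. The matching upper bound for the limit superior is Donnelly's theorem [D]. ∎

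## 8. Proof of Theorem C

Let $G=\mathrm{PGL}_N$, with the standard $U$ and $\psi$, so that $n=N(N-1)/2$. Identify $\mathfrak a$ with $\{y\in\mathbb R^N:\sum y_a=0\}$. We use the standard inner product, which only changes constants. The letter $c$ denotes positive constants that may vary, and $\rho$ is half the sum of the positive roots. Normalize $\|\phi_j\|=1$, and put
$$w_j(y)=e^{-2\langle\rho,y\rangle}|\mathcal F\phi_j(e^y)|^2,\qquad L_j=L(1,\phi_j,\mathrm{Ad}).$$

### 8.1. Applying Theorem B

The forms $\phi_j$ are invariant under $G(\widehat{\mathbb Z})$ and transform by a character of $K/K^0$, a group of order at most 2. By the Casselman–Shalika formula,
$$\mathcal F\phi_j(e^yt_{\mathbf m})=\delta_B^{1/2}(t_{\mathbf m})\,A_j(\mathbf m)\,\mathcal F\phi_j(e^y),$$
where $t_{\mathbf m}\in G(\mathbb A_f)$ is the diagonal element attached to $\mathbf m$ and $\delta_B$ is the modulus character.

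Take $x=e^yo$ and fix a character of $K/K^0$. Let $F_{\mathbf m}$ be the test function of this type and full level that is supported on $U(\mathbb A)e^yt_{\mathbf m}KG(\widehat{\mathbb Z})$ and has value $\delta_B^{1/2}(t_{\mathbf m})$ at $e^yt_{\mathbf m}$. These supports are disjoint, and their volumes modulo $U(\mathbb Q)$ are $c\,e^{-2\langle\rho,y\rangle}\delta_B^{-1}(t_{\mathbf m})$. Since $J=U$, only the trivial coset contributes to (1.1).

Polarize Theorem B and sum over the characters of $K/K^0$. For every $y$ and every $h\in C_c(\overline{\mathfrak a^+})$ we get
$$T^{n-d}\sum_jh(\lambda^{(j)}/T)\,w_j(y)\,A_j(\mathbf m)\overline{A_j(\mathbf m')}\longrightarrow c\,\delta_{\mathbf m,\mathbf m'}\int h\,d\lambda .\tag{8.1}$$
The proof of (3.1) shows that the left side is bounded locally uniformly in $y$. It remains to remove the archimedean factor from $w_j$.

### 8.2. The archimedean factor

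We use three known facts.

**(W1)** [H, Theorem 7.8; IS; GSW2]. For $\kappa$ in the monoid generated by the simple roots $\alpha_a$, define $c_\kappa(\nu)$ by
$$c_0=1,\qquad\langle\kappa,\kappa+\nu\rangle c_\kappa=2\sum_ac_{\kappa-\alpha_a},$$
with $c_\kappa=0$ outside the monoid. Put
$$M_\nu(y)=\sum_\kappa c_\kappa(\nu)e^{\langle\nu+2\kappa,y\rangle},\qquad C(\nu)=\prod_{a<b}\Gamma\Big(\frac{\nu_b-\nu_a}2\Big),\qquad\mathcal W_\nu=\sum_{w\in S_N}C(w\nu)M_{w\nu}.$$
Up to a constant, the factor $e^{\langle\rho,y\rangle}$ and a fixed translation $y_0$, the function $\mathcal W_\nu$ is the completed Jacquet–Whittaker function. It is entire in $\nu$, real analytic in $y$, and never identically zero in $y$.

**(W2)** The Rankin–Selberg formula for the norm (see [GSW1]) gives, for the Langlands parameter $\nu=\nu^{(j)}$ of $\phi_j$,
$$w_j(y)=\frac{c\,|\mathcal W_\nu(y+y_0)|^2}{L_j\,\mathsf G(\nu)},\qquad\mathsf G(\nu)=\prod_{a\ne b}\Big|\Gamma\Big(\frac{1+\nu_a-\nu_b}2\Big)\Big| .$$

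**(W3)** The parameter $\nu$ is a permutation of $-\bar\nu$, and $|\mathrm{Re}\,\nu_a|\le\frac12-\frac1{N^2+1}$ [LRS].

Fix a nonzero $\eta\in C_c^\infty(\mathfrak a)$ with $\eta\ge0$. For $\nu$ satisfying (W3), with $\lambda=\mathrm{Im}\,\nu$ in decreasing order, put
$$I(\nu)=\mathsf G(\nu)^{-1}\int\eta\,|\mathcal W_\nu|^2dy,\qquad D(\lambda)=\prod_{a<b}(1+\lambda_a-\lambda_b).$$

**Lemma 8.1.** *We have $D(\lambda)I(\nu)\gg1$ uniformly. As $\min_{a<b}(\lambda_a-\lambda_b)\to\infty$, the product $D(\lambda)I(\nu)$ tends to a positive constant.*

*Proof.* If all $|\mathrm{Re}\,\nu_a|\le\frac12$, then $|\langle\kappa,\kappa+\nu\rangle|\ge\frac12|\kappa|^2$, because $\kappa\in\mathbb Z^N$. Hence, for a constant $B$ and all $\kappa$ of height $l$,
$$|c_\kappa(\nu)|\le B^l/(l!)^2 .\tag{8.2}$$
In particular $e^{-\langle\nu,y\rangle}M_\nu(y)$ and its derivatives are bounded on compact sets, uniformly in $\nu$. By the reflection formula and (W3),
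$$\mathsf G(\nu)=\prod_{a<b}\frac\pi{|\cos\frac\pi2(\nu_a-\nu_b)|}\asymp\prod_{a<b}e^{-\pi(\lambda_a-\lambda_b)/2}.\tag{8.3}$$

*The limit.* Suppose all the differences $\lambda_a-\lambda_b$ tend to infinity. Then $\nu=i\lambda$ by (W3). We have $c_\kappa(w\nu)\to0$ when $\kappa$ is a simple root, and then for every $\kappa\neq0$ by the recursion. By (8.2), $M_{w\nu}(y)=e^{i\langle w\lambda,y\rangle}+o(1)$ on the support of $\eta$. All the numbers $|C(w\nu)|$ are equal, and the cross terms oscillate. Therefore
$$\int\eta|\mathcal W_\nu|^2\sim N!\,|C(\nu)|^2\int\eta .$$
Stirling's formula gives $|C(\nu)|^2/\mathsf G(\nu)\sim2^n/D(\lambda)$. This proves the second assertion.

*The lower bound.* It suffices to show that every sequence of parameters has a subsequence on which $D(\lambda)I(\nu)$ is bounded below. Pass to a subsequence on which $\{1,\dots,N\}$ splits into consecutive blocks, with $\lambda_a-\lambda_b$ bounded within blocks and tending to infinity between blocks.

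Write $\nu=i\Lambda+\zeta$, where $\Lambda$ is obtained by averaging $\lambda$ over each block. By (W3), the entries of $\zeta$ sum to zero on each block. We may assume $\zeta\to\zeta_\infty$. Let $W'\subset S_N$ be the subgroup preserving each block. Let $\mathcal W'_\zeta$ be the product of the functions $\mathcal W$ attached to the blocks. Let $C'(\nu)$ be the part of $C(\nu)$ coming from pairs in different blocks; it is $W'$-invariant.

Now let $\zeta$ vary in the domain where its block sums vanish and all $|\mathrm{Re}\,\zeta_a|<\frac12$. We claim that for $\varphi\in C_c^\infty(\mathfrak a)$, along the sequence of $\Lambda$,
$$C'(i\Lambda+\zeta)^{-1}\int\mathcal W_{i\Lambda+\zeta}(y)\,e^{-i\langle\Lambda,y\rangle}\varphi(y)\,dy\longrightarrow\int\mathcal W'_\zeta\,\varphi\,dy,\tag{8.4}$$
locally uniformly in $\zeta$. Both sides are holomorphic in $\zeta$. By Cauchy's formula on small circles in a generic direction, it is enough to prove this on compact sets where the entries of $\zeta$ within each block are distinct. There we treat the terms of (W1) separately.

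Let $w\in W'$. If $\kappa$ involves only roots within blocks, then $\langle\kappa,\Lambda\rangle=0$, and $c_\kappa(w\nu)$ is the corresponding coefficient for the blocks. Otherwise $\langle\kappa,\Lambda\rangle\to\infty$, so $c_\kappa(w\nu)\to0$. By (8.2), the terms with $w\in W'$ give the right side of (8.4).

Let $w\notin W'$, so that $|w\Lambda-\Lambda|\to\infty$. If $a<b$ and $(w\Lambda)_a<(w\Lambda)_b$, then
$$(w\Lambda)_b-(w\Lambda)_a\le2|w\Lambda-\Lambda|,$$
because $\Lambda_a\ge\Lambda_b$. Apart from bounded factors, only these inverted pairs contribute to the ratio $C(w\nu)/C'(\nu)$. By Stirling's formula, the ratio is therefore at most a fixed power of $|w\Lambda-\Lambda|$. The integral has phase $\langle w\Lambda-\Lambda,y\rangle$, so it decays faster than any such power. This proves (8.4).

Apply (8.4) with $\varphi=\eta\overline{\mathcal W'_{\zeta_\infty}}$. Along our sequence the limit is $\int\eta|\mathcal W'_{\zeta_\infty}|^2>0$. The Cauchy–Schwarz inequality gives $\int\eta|\mathcal W_\nu|^2\gg|C'(\nu)|^2$. Finally, Stirling's formula gives
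$$|C'(\nu)|^2\asymp\prod(\Lambda_a-\Lambda_b)^{\mathrm{Re}(\zeta_b-\zeta_a)-1}e^{-\pi(\lambda_a-\lambda_b)/2},$$
the product being over $a<b$ in different blocks. The exponents $\mathrm{Re}(\zeta_b-\zeta_a)$ cancel, since the block sums of $\zeta$ vanish. Together with (8.3), this gives $I(\nu)\gg1/D(\lambda)$. ∎

### 8.3. End of the proof

Integrate (8.1) against $\eta(y+y_0)$ and use (W2). For $h\in C_c(\overline{\mathfrak a^+})$ we get
$$T^{n-d}\sum_jh(\lambda^{(j)}/T)\,I(\nu^{(j)})\,\frac{A_j(\mathbf m)\overline{A_j(\mathbf m')}}{L_j}\longrightarrow c\,\delta_{\mathbf m,\mathbf m'}\int h\,d\lambda .\tag{8.5}$$
All error terms below are controlled by the diagonal cases, since $2|A_j(\mathbf m)A_j(\mathbf m')|\le|A_j(\mathbf m)|^2+|A_j(\mathbf m')|^2$.

Put $\Pi(\lambda)=\prod_{a<b}(\lambda_a-\lambda_b)$. If $h\in C_c(\mathfrak a^+)$, apply (8.5) to $h\Pi$. By Lemma 8.1,
$$T^n\,\Pi(\lambda^{(j)}/T)\,I(\nu^{(j)})=c+o(1)$$
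uniformly over the terms that occur. This proves Theorem C for such $h$.

For $0\le h\in C_c(\overline{\mathfrak a^+})$, Lemma 8.1 gives $I(\nu^{(j)})\gg T^{-n}$ for the terms that occur. So (8.5) yields
$$\limsup_{T\to\infty}T^{-d}\sum_jh(\lambda^{(j)}/T)\frac{|A_j(\mathbf m)|^2}{L_j}\ll\int h\,d\lambda ,$$
with a constant depending only on $N$ and the radius of the support. Any compactly supported Riemann integrable function can be approximated by elements of $C_c(\mathfrak a^+)$, with the error dominated by such an $h$ of arbitrarily small integral. This proves Theorem C. ∎
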